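\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Roman{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\sO}{\mathcal O}
\newcommand{\Fb}{\overline{\mathbb F}}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\arr}{\longrightarrow}

\begin{document}
\title{The Zariski Topology of Normal Projective Surfaces over $\Fb_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a normal projective surface over $\Fb_p$. By the work of Wiegand and Krauter, if any two curves on $X$ meet then $X$ is homeomorphic to the projective plane, whose topology does not depend on $p$. We treat surfaces which contain disjoint curves. If $X$ maps onto a curve, we show that every homeomorphism from $X$ to a normal projective surface comes from an isomorphism of perfections. If $X$ has only finitely many curves of non-positive self-intersection, we show that its homeomorphism type is given by a finite combinatorial datum. In particular this classifies up to homeomorphism all surfaces with polyhedral effective cone.
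\end{abstract}
\maketitle

\section*{Introduction}
Let $X$ be a \emph{surface}, by which we always mean a normal projective variety of dimension $2$ over an algebraically closed field $k$. Koll\'ar, Lieblich, Olsson and Sawin proved in \cite{KLOS} that the topological space of $X$ determines the scheme $X$ when $k$ is uncountable of characteristic $0$. In characteristic $p$ the most one can hope to recover is the perfection $X_\perf$.

Over $\Fb_p$ even this fails. R. Wiegand showed in \cite{Wie} that all irreducible affine varieties of dimension $2$ over these fields are homeomorphic. In \cite{WK} Wiegand and W. Krauter took up the projective case and characterized the space $\PP^2_{\Fb_p}$. It follows from their work that this space is independent of $p$ and is homeomorphic to every surface over $\Fb_p$ on which any two curves meet (see also \cite{KLOS}). This leaves the problem of classifying the surfaces which do contain disjoint curves, and as far as we know it has remained open. In this paper we solve it for two classes of surfaces, which behave in opposite ways.

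We call $X$ \emph{fibred} if it has a surjective morphism to a curve. In characteristic $0$ we set $X_\perf=X$.

\begin{mainthm}\label{rigid}
Let $X$ and $X'$ be surfaces over algebraically closed fields $k$ and $k'$, and assume that $X$ is fibred. Then every homeomorphism $X\arr X'$ is induced by an isomorphism of schemes $X_\perf\arr X'_\perf$. In particular, if $X$ and $X'$ are homeomorphic then $k\simeq k'$.
\end{mainthm}

Thus the plane over $\Fb_p$ does not remember $p$, while its blow-up at one point remembers its whole perfection.

As in \cite{KLOS}, the main task is to show that a homeomorphism takes pencils to pencils. The obstacle over $\Fb_p$ is that there are many infinite families of curves which meet each other only in a fixed finite set and yet lie in no pencil. A fibration allows us to exclude them. The separable degree of a curve over the base is a topological invariant, and it bounds the number of branches of the curve at any point. A branch can be very tangent to at most one among finitely many given curves. For curves which are separable over the base this already bounds the degree, as in Runge's method for integral points. The topology does not see inseparable degrees, however, and to deal with them we compare the orders of contact of the branches with the finite rank of the intersection form (see \ref{pencil}). Once pencils are known to be preserved, we recover the field from a theorem of Poizat, as is customary in model theoretic reconstruction results such as \cite{Zil}.

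For the second class we need some terminology. A set of irreducible curves on $X$ is \emph{negative} if it is finite and its intersection matrix is negative definite; the empty set is negative. An irreducible curve $C$ is \emph{special} if $C^2<0$, or if the set of irreducible curves disjoint from $C$ is not negative. Special curves satisfy $C^2\leq 0$ (see \ref{not negative}). We write $S(X)$ for their union.

\begin{mainthm}\label{flexible}
Let $X$ and $X'$ be surfaces over $\Fb_p$ and $\Fb_{p'}$, and assume that $X$ has finitely many special curves.
\begin{enumerate}
\item If $\Phi\colon X\arr X'$ is a homeomorphism, then $\Phi$ and $\Phi^{-1}$ preserve special curves and negative sets.
\item If $X'$ also has finitely many special curves, then every homeomorphism $S(X)\arr S(X')$ under which the negative sets of $X$ and $X'$ correspond extends to a homeomorphism $X\arr X'$.
\end{enumerate}
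\end{mainthm}

The homeomorphism type of such a surface is therefore given by a finite datum: the special curves, their points of intersection, and the list of negative sets. The case $S(X)=\emptyset$ is the result of \cite{WK}, and we use the same back and forth method.

Every surface with polyhedral effective cone, in particular every surface of Picard number at most $2$, falls under one of the two theorems. So does every smooth minimal surface which is not of general type, except possibly for some K3 surfaces of Picard number at most $4$ (see \ref{scope}). We do not reach all surfaces. The case left open is that of a surface which is not fibred and has infinitely many special curves.

\section{Preliminaries}
In this section $X$ is a surface over an algebraically closed field $k$. From now on a \emph{curve} on $X$ is an irreducible closed subset of dimension one.

We use Mumford's intersection numbers \cite{Mum}, which are computed by pulling back to a resolution. The space $N(X)$ of Weil $\R$-divisors modulo numerical equivalence has finite dimension $\rho$ and signature $(1,\rho-1)$. Two distinct curves have non-negative intersection number, and this number is zero exactly when they are disjoint.

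\begin{defn}
A \emph{fibration} is a morphism $\pi\colon X\arr B$ to a smooth projective curve such that $\pi_*\sO_X=\sO_B$. Its fibres are regarded as sets. A curve $D$ is \emph{horizontal} if it dominates $B$. Its \emph{separable degree} and \emph{inseparable degree} are then those of $k(D)/k(B)$.
\end{defn}

\begin{rmk}\label{fibration}
By Stein factorization a fibred surface has a fibration $\pi$. The field $k(B)$ is algebraically closed in $k(X)$, so all but finitely many fibres are irreducible. For the same reason, in characteristic $p$ a local parameter $t$ of $B$ is not a $p$-th power in $k(X)$. Thus $dt\neq0$ and $\pi$ is smooth on a dense open subset of $X$. The separable degree of a horizontal curve is the number of points in which it meets all but finitely many fibres.

Conversely, given infinitely many pairwise disjoint curves on $X$, there is a fibration of which all but finitely many of them are fibres. This is proved in \cite[Theorem 1.1]{BPS}, and in \cite{Tot} in the smooth case. In particular being fibred is a topological property.
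\end{rmk}

\begin{rmk}\label{not negative}
If a finite set of curves is not negative, it supports an effective $\R$-divisor $Z\neq 0$ with $Z^2\geq0$. Indeed, replacing the coefficients of a divisor by their absolute values does not decrease its square.

If $C^2>0$, the Hodge index theorem now shows that every finite set of curves disjoint from $C$ is negative, and so has fewer than $\rho$ elements. Hence $C$ is not special.
\end{rmk}

\begin{lem}\label{orthogonal}
Let $Z\neq0$ be an effective $\R$-divisor on $X$ with $Z^2\geq 0$, and consider an infinite set of curves disjoint from its support. Then there is a fibration of which all but finitely many of these curves are fibres.
\end{lem}
\begin{proof}
The class of $Z$ in $N(X)$ is not zero, so the intersection form is negative semidefinite on $Z^\perp$. Dividing by the radical and changing the sign we get a Euclidean space. The given curves with negative square define non-zero vectors in it, no two of which make an acute angle. There are therefore at most $2\rho$ of them. The other curves lie in the radical, so they are pairwise disjoint, and \ref{fibration} applies.
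\end{proof}

The next lemma is the source of all the flexibility over $\Fb_p$. For $T=\emptyset$ it is the main theorem of \cite{WK}.

\begin{lem}\label{extension}
Assume $k=\Fb_p$. Let $T$ be a negative set and let $Z$ be a finite union of curves containing those of $T$. Let $\Omega\subseteq Z$ be a finite set of closed points which misses the curves of $T$ and meets every other component of $Z$. Then there are infinitely many curves $C$ such that $C\cap Z=\Omega$.
\end{lem}
\begin{proof}
Over $\Fb_p$ a negative set on a smooth surface can be contracted to a projective surface \cite[Theorem 2.9]{Art}. Apply this on a resolution of $X$ to the exceptional curves together with the strict transforms of the curves in $T$. We get a morphism of surfaces $c\colon X\arr Y$ which maps the curves of $T$ onto a finite set $\Sigma$ and is an isomorphism from their complement to $Y\setminus\Sigma$. Let $W=c(Z)$, with its reduced structure, and regard $\Omega$ as a subset of $W\setminus\Sigma$. Let $H$ be an ample line bundle on $Y$.

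We claim that a power of $H|_W$ has a section vanishing exactly on $\Omega$. We may ignore the isolated points of $W$. Let $\nu\colon \widetilde W\arr W$ be the normalization. The set $\nu^{-1}(\Omega)$ meets every component of $\widetilde W$, and line bundles of degree zero on these components are torsion. Hence a power of $\nu^*H$ has a section $s$ vanishing exactly on $\nu^{-1}(\Omega)$. Trivialize $H$ around each singular point $w$ of $W$, and restrict $s$ to the part of the conductor subscheme lying over $w$. The result is nilpotent if $w\in\Omega$. Otherwise it is a unit in a finite $\Fb_p$-algebra, so it has finite order. A suitable power of $s$ thus restricts to $0$ or to $1$ over each $w$, and it descends to $W$. This proves the claim.

After taking a further power, the section lifts to a section $\tilde s$ of some $H^m$ on $Y$, and the sections of $H^m$ vanishing on $W$ embed $Y\setminus W$ in a projective space. Add a general such section to $\tilde s$. The zero set of the sum has pure dimension one and meets $W$ in $\Omega$. It is irreducible outside $W$ by Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jou}, hence irreducible. We obtain infinitely many curves in this way, and their preimages in $X$ have the required property.
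\end{proof}

We now prepare the criterion for a family of curves to come from a pencil. The sequences in the following lemma are the pseudo-convergent, pseudo-divergent and pseudo-stationary sequences of valuation theory (see \cite{Cha}).

\begin{lem}\label{sequences}
Let $(y_i)_{i\geq1}$ be distinct elements of a field $L$ with a real valuation $v$. After passing to a subsequence the following hold.
\begin{enumerate}
\item There is a real sequence $(r_i)$, which is constant or strictly monotone, such that $v(y_i-y_j)=\min(r_i,r_j)$ for all $i\neq j$.
\item For every $z\in L$ there is $\tau\in\R\cup\{\infty\}$ such that $v(y_i-z)=\min(r_i,\tau)$ for all $i$ with at most one exception. For $z=y_h$ one can take $\tau=r_h$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $v_{ij}=v(y_i-y_j)$. For $i<j<l$ the minimum of $v_{ij},v_{il},v_{jl}$ is attained at least twice. Colour the triple according to which of the three numbers, if any, is larger than the other two. By Ramsey's theorem we can assume that all triples have the same colour.

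If none is larger, all the $v_{ij}$ are equal. If $v_{jl}$ is larger, then $v_{ij}$ for $i<j$ is a strictly increasing function of $i$ alone. If $v_{ij}$ is larger, it is a strictly decreasing function of $j$ alone, and we drop the first term. The last colour would give $v_{13}>v_{12}=v_{24}>v_{34}=v_{13}$, so it does not occur. This proves (1).

For (2) put $w_i=v(y_i-z)$. If $w_h>r_h$ for some $h$, then $w_i=\min(r_i,r_h)$ for all $i\neq h$. If $w_i=r_i$ for all $i$, take $\tau=\infty$. In the remaining case $w_i\leq r_i$ for all $i$ and $w_h<r_h$ for some $h$, and we take $\tau=w_h$. Let $i\neq h$. If $r_i>\tau$ then $v_{ih}>w_h$, so $w_i=\tau$. If $r_i\leq\tau$ then $w_i\geq\min(v_{ih},w_h)=r_i$, so $w_i=r_i$.
\end{proof}

\begin{prop}\label{pencil}
Let $\pi\colon X\arr B$ be a fibration and let $\Sigma$ be a finite set of closed points at which $\pi$ is smooth. Let $D_1,D_2,\dots$ be distinct horizontal curves of bounded separable degree such that $D_i\cap D_j\subseteq\Sigma$ for $i\neq j$. Then there are a birational morphism of surfaces $\widetilde X\arr X$, which is an isomorphism over $X\setminus\Sigma$, and a fibration of $\widetilde X$ which has the strict transforms of infinitely many $D_i$ among its fibres.
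\end{prop}
\begin{proof}
We are free to pass to subsequences. A singular point of $X$ lies on at most one $D_i$, so we can assume that all the $D_i$ are Cartier divisors. Let $q_i$ be the inseparable degree of $D_i$ and set $\delta_i=D_i/q_i\in N(X)$.

We first express the numbers $\delta_i\cdot\delta_j$ in terms of branches. Let $L$ be an algebraic closure of $k((t))$, with the valuation $v$ such that $v(t)=1$. For each $x\in\Sigma$ write $\widehat\sO_{X,x}=k[[t,y]]$, where $t$ is a local parameter at $\pi(x)$. By Weierstrass preparation $D_i$ is defined at $x$ by a distinguished polynomial $f_{i,x}\in k[[t]][y]$, which is $1$ if $x\notin D_i$. The algebra $L[y]/(f_{i,x})$ is a direct factor of $k(D_i)\otimes_{k(B)}L$. Hence each root of $f_{i,x}$ has multiplicity $q_i$, and the number of distinct roots is at most the separable degree of $D_i$. We can assume that this number does not depend on $i$ and write
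\[
f_{i,x}=\prod_{a\in A_x}(y-y_{i,a})^{q_i},
\]
where the $A_x$ are disjoint finite sets. Let $\Pi=\bigcup_x A_x\times A_x$ and $n=|\Pi|$. Local intersection numbers are valuations of resultants, so
\begin{equation}\label{contact}
\delta_i\cdot\delta_j=\sum_{(a,c)\in\Pi}v(y_{i,a}-y_{j,c})\qquad\text{for } i\neq j.
\end{equation}
In particular all the terms of this sum are finite. If $n=0$ the curves are disjoint and we are done by \ref{fibration}, so assume $n>0$.

Apply \ref{sequences} to each of the sequences $(y_{i,a})_i$, and call $r_a=(r_{i,a})_i$ the resulting real sequences. For every $h$ we obtain numbers $\tau^h_{a,c}$, with $\tau^h_{a,a}=r_{h,a}$, and a set $I_h$ of at most $n$ indices, which contains $h$, such that
\begin{equation}\label{minimum}
v(y_{i,a}-y_{h,c})=\min(r_{i,a},\tau^h_{a,c})\qquad\text{for }(a,c)\in\Pi\text{ and } i\notin I_h.
\end{equation}

We claim that all the $r_a$ are constant. Let $V$ be the space of real sequences spanned by the constants, the $r_a$, and the sequences $(\delta_i\cdot\gamma)_i$ with $\gamma\in N(X)$. It has finite dimension. There is therefore an index $i_0$ such that every element of $V$ which vanishes for $i\gg0$ vanishes for all $i\geq i_0$.

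Fix $h$. Since $r_a$ is monotone, the sequence $\min(r_{i,a},\tau^h_{a,c})$ agrees for $i\gg0$ either with $r_a$ or with the finite constant $\tau^h_{a,c}$. Let $e_{a,c}\in V$ be one of these two sequences with which it eventually agrees. Then
\begin{equation}\label{upper}
e_{a,c}(i)\geq\min(r_{i,a},\tau^h_{a,c})\qquad\text{for all }i.
\end{equation}
By \eqref{contact} and \eqref{minimum} the equality
\begin{equation}\label{eventual}
\delta_i\cdot\delta_h=\sum_{(a,c)\in\Pi}e_{a,c}(i)
\end{equation}
holds for $i\gg0$. Both sides lie in $V$, so it holds for all $i\geq i_0$. Comparing again with \eqref{contact} and \eqref{minimum}, we see that all the inequalities \eqref{upper} are equalities when $i\geq i_0$ and $i\notin I_h$.

The index $i_0$ does not depend on $h$. We may thus take $h>i_0+n$ and choose $i\notin I_h$ with $i_0\leq i<h$. If $r_a$ is strictly increasing, then $e_{a,a}(i)=r_{h,a}>r_{i,a}$. If $r_a$ is strictly decreasing, then $e_{a,a}(i)=r_{i,a}>r_{h,a}$. In both cases \eqref{upper} is strict for $c=a$. This contradiction proves the claim.

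The claim has two consequences. By \eqref{eventual}, for each $h$ the number $\delta_i\cdot\delta_h$ is independent of $i\geq i_0$, the value $i=h$ being allowed. By \eqref{minimum}, for each $j$ the numbers $v(y_{i,a}-y_{j,c})$ are independent of $i\notin I_j$.

Fix $n+2$ indices which are at least $i_0$. For every $j$ two of them lie outside $I_j$, so the same two do for all $j$ in an infinite set $J$. Renumber so that they are $1$ and $2$, and put $Z_1=q_2D_1$ and $Z_2=q_1D_2$. The two consequences give
\[
Z_1\cdot(Z_1-Z_2)=0\qquad\text{and}\qquad v\big(f_{1,x}^{q_2}(y_{j,c})\big)=v\big(f_{2,x}^{q_1}(y_{j,c})\big)
\]
for all $j\in J$, $x\in\Sigma$ and $c\in A_x$. The second equality says that $Z_1$ and $Z_2$ pull back to the same divisor on the normalization of $D_j$.

Let $b\colon\widetilde X\arr X$ be the normalized blow-up of the ideal $\sO_X(-Z_1)+\sO_X(-Z_2)$, whose zero set is contained in $\Sigma$. Then $b^*Z_1=E+M_1$ and $b^*Z_2=E+M_2$, where $E$ is exceptional and $M_1,M_2$ are disjoint effective Cartier divisors. We have $M_1\neq0$ and
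\[
M_1^2=M_1\cdot(M_1-M_2)=M_1\cdot b^*(Z_1-Z_2)=Z_1\cdot(Z_1-Z_2)=0.
\]
For $j\in J$ the divisors $M_1$ and $M_2$ have the same pullback to the normalization of $D_j$. As they are disjoint, this pullback is zero. So the strict transform of $D_j$ is disjoint from $M_1$, and we conclude by \ref{orthogonal}.
\end{proof}

Finally we recall two facts from model theory.

\begin{rmk}\label{definable}
A set is \emph{definable} over $k$ if it is the set of $k$-points of a constructible subset of a quasi-projective $k$-scheme. A map is definable if its graph is. By Chevalley's theorem these notions are stable under images, compositions and inverses of bijections.
\begin{enumerate}
\item A definable function from a variety $Y$ to $k$ agrees on a dense open subset with an element of the perfect closure $k(Y)^\perf$. Indeed over a dense open subset its graph is a variety which maps bijectively to that subset.
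\item An infinite field whose underlying set and operations are definable over $k$ is isomorphic to $k$ by a definable map \cite[Theorem 4.15]{Poi}.
\end{enumerate}
\end{rmk}

\section{Theorems \ref{rigid} and \ref{flexible}}

\begin{proof}[Proof of Theorem \ref{rigid}]
Let $\Phi\colon X\arr X'$ be a homeomorphism and let $\pi$ be a fibration of $X$. By \ref{fibration} there is a fibration $\pi'$ of $X'$ such that $\Phi$ takes all but finitely many fibres of $\pi$ to fibres of $\pi'$. Counting points on these fibres, we see that $\Phi$ preserves horizontal curves and their separable degrees.

We first show that $\Phi$ takes general pencils to pencils. Embed $X$ in $\PP^N$ so that it lies in no hyperplane. For linear forms $\ell,m$ set
\[
\Sigma=X\cap\{\ell=m=0\},\qquad X_\ell=X\setminus\{\ell=0\},\qquad D_\lambda=X\cap\{m=\lambda\ell\}\quad(\lambda\in k).
\]
Call the function $f=m/\ell$ on $X_\ell$ \emph{good} if $\Sigma$ is finite, $\pi'$ is smooth at the points of $\Phi(\Sigma)$, and all but finitely many $D_\lambda$ are irreducible. By \ref{fibration} and Bertini's theorem, a general pair $\ell,m$ gives a good function.

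Let $f$ be good. The irreducible $D_\lambda$ are horizontal of bounded degree and meet each other only in $\Sigma$. Hence \ref{pencil} applies to their images. We get a birational morphism $\widetilde X'\arr X'$, which is an isomorphism outside $\Phi(\Sigma)$, and a fibration $g$ of $\widetilde X'$ which has the strict transforms of infinitely many $\Phi(D_\mu)$ among its fibres.

Now take any irreducible $D_\lambda$. The strict transform of $\Phi(D_\lambda)$ has only finitely many points over $\Phi(\Sigma)$, and it meets the other strict transforms nowhere else. So it misses some fibre of $g$, and is therefore contained in a fibre. As $g$ has finitely many reducible fibres, all but finitely many of the sets $\Phi(f^{-1}(\lambda))$ are fibres of $g$ restricted to $\Phi(X_\ell)$. The remaining ones are non-empty closed subsets of $\Phi(X_\ell)$, and we redefine $g$ on each of them by giving it a new value. This yields a set $C_f$ and a map $g_f\colon\Phi(X_\ell)\arr C_f$, both definable over $k'$, and a bijection $\sigma_f\colon k\arr C_f$ such that
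\begin{equation}\label{transport}
g_f\circ\Phi=\sigma_f\circ f\qquad\text{on the closed points of }X_\ell .
\end{equation}

Next we recover the field. Choose a general basis $\ell_0,\dots,\ell_N$ of the linear forms, and set $U=X_{\ell_0}$ and $x_j=\ell_j/\ell_0$. Then the functions
\[
x_1,\ \dots,\ x_N,\qquad x_1+x_2,\qquad x_1/x_2=\ell_1/\ell_2
\]
are good. Moreover, for $j\geq2$ the forms $\ell_0,\ell_1,\ell_j$ have no common zero on $X$, so $(x_1,x_j)\colon U\arr\mathbb A^2$ is surjective. Write $C=C_{x_1}$ and $\sigma=\sigma_{x_1}$.

For $f=x_j$, $x_1+x_2$, $x_1/x_2$, let $Z_f\subseteq U$ be the closed subset given by $x_j=x_1$, $x_2=0$, $x_2=1$ respectively. On $Z_f$ we have $f=x_1$, and $x_1$ takes every value there. By \eqref{transport} the graph of $\sigma_f\circ\sigma^{-1}$ is the image of $\Phi(Z_f)$ under $(g_{x_1},g_f)$, so this bijection is definable. We can therefore assume that $C_f=C$ and $\sigma_f=\sigma$ for all these $f$.

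Transport the field structure of $k$ to $C$ along $\sigma$. The graph of addition is the image of $\Phi(U)$ under $(g_{x_1},g_{x_2},g_{x_1+x_2})$. The graph of division is the image of $\Phi(U\cap X_{\ell_2})$ under $(g_{x_1},g_{x_2},g_{x_1/x_2})$. Hence $C$ is a field definable over $k'$. By \ref{definable} (2) we can assume that $C=k'$ and that $\sigma\colon k\arr k'$ is an isomorphism of fields.

By \ref{definable} (1) each function $\sigma\circ x_j\circ\Phi^{-1}=g_{x_j}$ agrees on a dense open subset with some $x'_j\in k'(X')^\perf$. Since the $x_j$ generate $k(X)$ over $k$, there is a homomorphism $\theta\colon k(X)^\perf\arr k'(X')^\perf$ extending $\sigma$ such that, for each $h$,
\begin{equation}\label{generic}
\theta(h)(\Phi(z))=\sigma(h(z))\qquad\text{for all closed points $z$ of a dense open subset of }X.
\end{equation}
The $x'_j$ separate the points of a dense open subset of $X'$, so $k'(X')^\perf$ is purely inseparable over $k'(x'_1,\dots,x'_N)$. Thus $\theta$ is an isomorphism.

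It remains to compare local rings. Let $z\in X$ be a closed point and let $h\in k(X)^\perf$ be non-constant. Say that $h$ is \emph{determinate} at $z$ if $h$ or $1/h$ lies in $\sO_{X,z}^\perf$; it then has a value in $\PP^1(k)$. Take any dense open set on which $h$ is regular, and let $L_\lambda$ be the closure in $X$ of its subset $\{h=\lambda\}$. If $h$ is determinate at $z$, then $z$ lies on at most one $L_\lambda$.

If $h$ is not determinate at $z$, then $z$ lies on all but finitely many $L_\lambda$. To see this we can assume $h\in k(X)$. By Zariski's main theorem the closure $\Gamma\subseteq X\times\PP^1$ of the graph of $h$ contains $\{z\}\times\PP^1$. The fibre of $\Gamma$ over $\lambda$ has pure dimension one, and for all but finitely many $\lambda$ each of its components meets the preimage of the chosen open set. For such $\lambda$ we get $z\in L_\lambda$.

The same criterion holds on $X'$. So \eqref{generic} shows that $h$ is determinate at $z$ if and only if $\theta(h)$ is determinate at $\Phi(z)$.

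Let $h\neq0$ lie in the maximal ideal of $\sO_{X,z}^\perf$. Choose $h_1$ in the same ideal so that $h$ and $h_1$ vanish on no common curve through $z$. Then $h/h_1$ is not determinate at $z$. Hence $\theta(h)$ and $\theta(h_1)$ are determinate at $\Phi(z)$ while their ratio is not, and this forces the value of $\theta(h)$ to be $0$ or $\infty$. The same conclusion holds for $h/(1+h)$. If $\theta(h)$ had the value $\infty$, then $\theta(h/(1+h))$ would have the value $1$. So $\theta(h)$ has the value $0$.

It follows that $\theta(\sO_{X,z}^\perf)\subseteq\sO_{X',\Phi(z)}^\perf$. The same argument applied to $\theta^{-1}$ and $\Phi^{-1}$ gives equality. The ring of sections of $\sO_{X_\perf}$ over a non-empty open set is the intersection of the local rings at its closed points, and likewise for $X'$. Hence $\Phi$ and $\theta^{-1}$ define an isomorphism $X_\perf\arr X'_\perf$.
\end{proof}

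\begin{proof}[Proof of Theorem \ref{flexible}]
An irreducible fibre of a fibration is disjoint from infinitely many curves, so it is special. Hence $X$ is not fibred, and by \ref{fibration} neither is any surface homeomorphic to it. On a surface over $\Fb_p$ which is not fibred, a finite set $T$ of curves is negative if and only if infinitely many curves are disjoint from all the members of $T$. One implication is \ref{extension}, with $Z$ the union of $T$ and $\Omega=\emptyset$. The other follows from \ref{not negative} and \ref{orthogonal}. Thus negative sets, and with them special curves, are described by the topology alone. This proves (1).

For (2), let $\varphi_0\colon S(X)\arr S(X')$ be the given homeomorphism. Suppose it has been extended to a homeomorphism $\varphi\colon Z\arr Z'$ between finite unions of curves, and let $C$ be a curve on $X$ not contained in $Z$. We show that $\varphi$ extends to $Z\cup C$.

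Since $C$ is not special, the set $T$ of curves disjoint from it is negative. The members of $T$ have negative square, so they are components of $S(X)$, and $\varphi(T)$ is negative by hypothesis. The finite set $\Omega=C\cap Z$ misses the curves of $T$ and meets every other component of $Z$. By \ref{extension}, applied on $X'$ to $\varphi(T)$, $Z'$ and $\varphi(\Omega)$, there is a curve $C'$ with $C'\cap Z'=\varphi(\Omega)$.

The closed points of $C\setminus\Omega$ and those of $C'\setminus\varphi(\Omega)$ form countably infinite sets. Extend $\varphi$ by any bijection between them, and send the generic point of $C$ to that of $C'$. The closed subsets of a finite union of curves are the finite unions of components and closed points, so this is a homeomorphism $Z\cup C\arr Z'\cup C'$.

In the same way we can add any given curve of $X'$ to the image of $\varphi$. Both surfaces have countably many curves, and every closed point lies on one of them. Alternating the two steps we obtain bijections between the closed points and between the curves of $X$ and $X'$ which respect incidence. Together with the generic points they form a homeomorphism $X\arr X'$ extending $\varphi_0$.
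\end{proof}

\begin{rmk}\label{scope}
Suppose that the closed effective cone in $N(X)$ is polyhedral, which is automatic for $\rho\leq2$. Then $X$ is fibred or has finitely many special curves. Indeed, curves with negative square span distinct extremal rays, so there are finitely many of them. A curve $C$ with $C^2=0$ is nef, so it lies on the boundary of the cone. It is therefore orthogonal to one of the finitely many nef classes which define the facets, and by the Hodge index theorem it is proportional to that class. Distinct curves of square zero on the same ray are disjoint. So if there are infinitely many curves of square zero, $X$ is fibred by \ref{fibration}.

Among smooth surfaces the following are fibred: those of Kodaira dimension $1$, those of Kodaira dimension $-\infty$ other than $\PP^2$, Enriques surfaces, bielliptic and quasi-bielliptic surfaces, non-simple abelian surfaces, and K3 surfaces with $\rho\geq5$. The plane and the simple abelian surfaces have no special curves. This justifies the statement made in the Introduction.

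Toric surfaces show both behaviours. Such a surface is fibred exactly when its fan contains two opposite rays. Otherwise its special curves are the invariant curves with negative square, and their incidences and intersection numbers depend only on the fan. Hence, for $p\neq p'$, the projective toric surfaces over $\Fb_p$ and $\Fb_{p'}$ defined by the same fan are homeomorphic if and only if the fan has no pair of opposite rays.
\end{rmk}

\end{document}
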